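# The Eisenbud–Goto bound holds for toric varieties up to a polylogarithmic factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a nondegenerate projective toric variety, of any dimension and not necessarily normal, and put $g=\deg X-\operatorname{codim}X+1$. The toric case of the Eisenbud–Goto conjecture predicts $\operatorname{reg}I_X\le g$. We prove $\operatorname{reg}I_X\le Cg(\log g)^{18}$ with an absolute constant $C$. The best previous bound in terms of the degree alone was superexponential. We also bound all syzygy degrees of all initial ideals of $I_X$ nearly linearly in $\deg X$.

## 1. Introduction

Kahle and Miller [KM] decompose binomial ideals into components governed by *mesoprimes*. In a polynomial ring these are lattice ideals, up to coefficients and added variables, and toric ideals are the basic case. They ask about the homological invariants and test sets of binomial ideals [KM, §17]. Already for toric ideals, the size of these objects is the subject of a long-standing conjecture.

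Let $A=\{a_1,\dots,a_n\}\subset\mathbb Z^d\times\{1\}$ generate $\mathbb Z^{d+1}$. Let $I_A\subset S=\Bbbk[x_1,\dots,x_n]$ be its toric ideal over any field. The degree $V$ of $I_A$ is the normalized volume of $P=\operatorname{conv}A$. Its codimension is $c=n-d-1$, which we assume positive. Put
$$g=V-c+1\ge2 .$$

Eisenbud and Goto [EG] conjectured $\operatorname{reg}I\le\deg I-\operatorname{codim}I+1$ for nondegenerate homogeneous primes. McCullough and Peeva [MP] showed that no polynomial in the degree bounds the regularity of all primes. The toric case is open; see [S2, §4] and [CH].

### Previous results

The inequality $\operatorname{reg}I_A\le g$ is known for Cohen–Macaulay rings [EG], for curves [GLP], in codimension two [PS], and for several simplicial classes [HH, N, GGG].

For arbitrary $A$, Sturmfels proved that reduced Gröbner bases have degree at most $cV$, which gives
$$\operatorname{reg}I_A\le \tfrac12\,ncV$$
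([S2], [PS, (7.2)]). Both $n$ and $c$ can be of the order of $V$. The best bound in terms of $V$ alone is $V^V(V-1)$, due to Caviglia and Hilmer [CH].

### New results

All constants, named or implied, are absolute.

**Theorem A.** $\operatorname{reg}I_A\le Cg(\log g)^{18}$.

**Theorem B.** Let $J$ be $I_A$ or any monomial initial ideal of $I_A$. Then $\operatorname{Tor}_i^S(J,\Bbbk)_m=0$ for all $i$ and all $m>CV(\log V)^{18}$.

**Theorem C.** Every reduced Gröbner basis of a homogeneous lattice ideal of degree $V$ consists of elements of degree at most $CV(\log 2V)^{10}$.

Theorem C extends to homogeneous mesoprimes in polynomial rings, by extending the field and rescaling the variables. Hypersurfaces show that all three theorems are optimal up to the logarithmic factors. We do not prove the exact inequality $\operatorname{reg}I_A\le g$.

**Corollary D.** For $N\ge Cg(\log g)^{18}$, the size of the $N$-fold sumset $NA$ is given by a polynomial in $N$. If the projective variety of $A$ is normal, then $NA=NP\cap\mathbb Z^{d+1}$ for these $N$.

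Indeed, in degrees $N\ge\operatorname{reg}I_A$ the Hilbert function of $S/I_A$ equals its Hilbert polynomial, and $H^1_{\mathfrak m}(S/I_A)_N=0$. The previous bound for the first threshold was $n^2\Delta-n+1$, where $\Delta\le V$ is the largest normalized volume of a simplex in $A$ [GSW]. The threshold equals $V-d-1$ when $n=d+2$ [CG].

### Method

After projecting along a subspace of polylogarithmic dimension, the points of $A$ collapse into blocks that are almost linearly independent (§3). This bounds Gröbner basis elements and edges of fibers (§4). It also shows that, for most blocks, projection along a difference of two points of the block has small volume. Two such directions let us round points of a fiber with small error (§5), and this excludes syzygies of high degree (§6). Varieties with $V>4g$ are treated separately (§7).

## 2. Configurations and volumes

For a real vector $u$, write $u=u^+-u^-$ and $|u|=\sum|u_i|$. Put $e_F=\sum_{i\in F}e_i$.

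We need quotients of $A$, so we allow torsion and repeated points. A *configuration* is an abelian group $\Gamma$ with generators $a_1,\dots,a_n$ and a homomorphism $\deg:\Gamma\to\mathbb Z$ with $\deg a_i=1$. Write
$$Au=\sum u_ia_i,\qquad L=\{u\in\mathbb Z^n:Au=0\},\qquad \Gamma^0=\ker\deg .$$
Independence, spans and convex hulls refer to $\Gamma_{\mathbb R}=\Gamma\otimes\mathbb R$. A *fiber* is a set $\{p\in\mathbb N^n:Ap=b\}$.

For a finitely generated abelian group $H$, normalize Lebesgue measure on $H_{\mathbb R}$ so that the image of $H$ has covolume $|H_{\rm tors}|$. If elements of $H$ form a basis of $H_{\mathbb R}$, the volume of their parallelepiped is the index of the subgroup they generate. These measures are multiplicative in short exact sequences.

Let $P$ and $\mathcal C$ be the convex hull and the cone of the $a_i$, and let $d=\dim P$. Define
$$V=V(\Gamma)=d!\operatorname{vol}_{\Gamma^0}(P)=\int_{\mathcal C}\exp(-\deg z)\,dz .$$
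This positive integer is the degree of the lattice ideal $I_L=\langle x^{u^+}-x^{u^-}:u\in L\rangle$. Its complex variety $X_L\subset\mathbb P^{n-1}$ consists of $|\Gamma_{\rm tors}|$ translates of a toric variety [ES, S1].

For $\delta_1,\dots,\delta_m\in\Gamma^0$, put $V(\delta_1,\dots,\delta_m)=V(\Gamma/\langle\delta_1,\dots,\delta_m\rangle)$ if the $\delta_i$ are independent, and $0$ otherwise.

Let $H\subset\Gamma^0$ have rank $r$, and let $Q\subset P$ be a convex set in a translate of $H_{\mathbb R}$. The section–projection inequality of Rogers and Shephard [RS] says
$$r!\operatorname{vol}_H(Q)\cdot V(\Gamma/H)\le V .$$
The first two facts below are special cases. The third is Cauchy's projection formula.

* **(V1)** If $\Gamma_T$ is the configuration generated by $(a_i)_{i\in T}$, then $V(\Gamma_T)\,V(\Gamma/\Gamma_T^0)\le V$.
* **(V2)** If $t\delta\in P-P$, then $|t|\,V(\delta)\le V$. In particular, identifying two generators does not increase the volume.
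* **(V3)** The function $\delta\mapsto V(\delta)$ is a nonnegative combination of absolute values of linear forms.

For $s_1,\dots,s_r\in\Gamma$ spanning $\Gamma_{\mathbb R}$, let $Z(s_1,\dots,s_r)$ be the volume of the zonotope $\sum[0,s_i]$. The zonotope is tiled by parallelepipeds, one for each basis among the $s_i$ [Sh]. So $Z$ is the sum of the indices of these bases, and a generic translate of the zonotope contains the images of exactly $Z$ elements of $\Gamma$.

**Lemma 2.1.**

(a) If $(a_i)_{i\in T}$ spans $\Gamma_{\mathbb R}$ and has exactly $c$ independent relations, then $Z(a_i:i\in T)\le(2c)^cV$, where $0^0=1$.

(b) If $L$ has rank $c\ge1$, it contains some $u\ne0$ with $|u|\le2c^2V^{1/c}$.

*Proof.* Passing from $\Gamma_T$ to $\Gamma$ multiplies $Z$ by $[\Gamma:\Gamma_T]=V(\Gamma/\Gamma^0_T)$. By (V1) we may assume $T=\{1,\dots,n\}$. The case $c=0$ is trivial.

Let $b_i\in\operatorname{Hom}(L,\mathbb Z)$ be the coordinate functions, so $\sum b_i=0$. We first claim that for disjoint index sets $T_1,\dots,T_c$,
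$$D:=\Big|\det\Big(\sum_{i\in T_1}b_i,\dots,\sum_{i\in T_c}b_i\Big)\Big|\le V. \tag{1}$$
If $D\neq0$, these sets are nonempty, and so is the complement $T_0$ of their union. Intersect $X_L$ with the linear space parametrized by $x_i=t_m$ for $i\in T_m$, $0\le m\le c$. In the torus, with $t_0=1$, the intersection is given by
$$\prod_{m\ge1} t_m^{\sum_{i\in T_m}u_i}=1\qquad(u\in L).$$
It therefore has $D$ isolated points. Bézout's inequality [F, Example 8.4.2] gives (1).

Let $\mathcal Z=\sum[0,b_i]$. The determinant of the $c$ vectors $\sum_i t_{im}b_i$ is an affine function of $(t_{i1},\dots,t_{ic})$ for each fixed $i$. By (1), its absolute value is at most $V$ whenever all $t_{im}\ge0$ and $\sum_m t_{im}\le1$. Hence
$$|\det(z_1,\dots,z_c)|\le c^cV\qquad\text{for all }z_1,\dots,z_c\in\mathcal Z .$$
Choose the $z_m$ to maximize this determinant. Cramer's rule gives $\mathcal Z\subset\sum[-z_m,z_m]$, so $\operatorname{vol}\mathcal Z\le(2c)^cV$.

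For $|I|=c$, the cokernel of $L\to\mathbb Z^I$ is $\Gamma/\langle a_i:i\notin I\rangle$. Thus $\operatorname{vol}\mathcal Z=Z(a_1,\dots,a_n)$, which proves (a).

Minkowski's linear forms theorem gives $0\ne u\in L$ with $|z_m(u)|\le cV^{1/c}$ for all $m$. Since $|u|/2=z(u)$ for $z=\sum_{u_i>0}b_i\in\mathcal Z$, part (b) follows. ∎

We also use a standard consequence of Auerbach's lemma.

**Lemma 2.2.** For a subspace $U\subset\mathbb R^r$ there are $s_i\ge0$ with $\sum s_i\le\dim U$ and $|w_i|\le s_i|w|$ for all $w\in U$.

*Proof.* Choose a basis $w^1,w^2,\dots$ of $U$ with $|w^m|=1$ and maximal determinant. Every $w\in U$ has coefficients of absolute value at most $|w|$ in this basis. Take $s_i=\sum_m|w_i^m|$. ∎

## 3. Blocks

Fix an integer $\ell\ge2$ with $V\le2^\ell$, and put $k=4\ell^3$ and $\kappa=k\ell$. The next statement resembles the Cayley decompositions of [HNP]. Allowing a few relations in the quotient makes the dimension bound polylogarithmic in $V$.

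**Proposition 3.1.** There is a subspace $E\subset\Gamma^0_{\mathbb R}$ of dimension at most $k$ such that the *distinct* images of the $a_i$ in $\Gamma_{\mathbb R}/E$ have fewer than $\ell$ independent relations.

*Proof.* Start with $E=0$. Consider the torsion-free configuration generated by the distinct images modulo $E$. Its volume is at most $2^\ell$.

Suppose it has at least $\ell$ independent relations, and choose a subset with exactly $\ell$. By (V1) and Lemma 2.1(b), there is a relation whose support $T$ has at most $4\ell^2$ elements. These points are distinct and dependent. They therefore have volume at least $2$, since a unimodular simplex has no lattice points besides its vertices.

Enlarge $E$ by the differences of the points of $T$. By (V1), the volume of the quotient is at least halved. So the process stops after at most $\ell$ steps. ∎

Fix such an $E$. Two indices lie in the same *block* if their points agree modulo $E$. For $u\in L$ and a block $\beta$, put $u(\beta)=\sum_{i\in\beta}u_i$. The vectors $(u(\beta))_\beta$ lie in a space of dimension less than $\ell$.

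If we divide $\Gamma$ by differences of points within blocks, the image of $E$ still satisfies Proposition 3.1, with the same blocks.

**Proposition 3.2.** For each block $\beta$, let $\delta_\beta=a_{y_\beta}-a_{x_\beta}$ with $x_\beta,y_\beta\in\beta$. Then
$$\sum_\beta V(\delta_\beta)\le\kappa V .$$

*Proof.* Use bars for images modulo $E$. For $m\in\bar{\mathcal C}$, let $K(m)$ be the set of points of $\mathcal C$ above $m$. It is a compact convex set in a translate of $E$. Put
$$f_\beta(m)=\frac{d}{dt}\Big|_{t=0^+}\operatorname{vol}_E\big(K(m)+t[0,\delta_\beta]\big),$$
which measures the projection of $K(m)$ along $\delta_\beta$. With compatible measures and $d\gamma=\exp(-\deg m)\,dm$, Fubini's theorem gives
$$V=\int\operatorname{vol}_EK(m)\,d\gamma,\qquad V(\delta_\beta)=\int f_\beta\,d\gamma .$$

The polytope $\{\mu\ge0:\sum\mu_\beta\bar a_\beta=m\}$ has dimension less than $\ell$. Let $\mu^*_\beta(m)$ be the maximum of $\mu_\beta$ on it. By the Minkowski–Radon inequality, its centroid $\mu$ satisfies $\mu_\beta\ge\mu_\beta^*(m)/\ell$ for all $\beta$.

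The set $K(m)$ contains $\sum\mu_\beta[a_{x_\beta},a_{y_\beta}]$. Linearity and monotonicity of mixed volumes give $\sum\mu_\beta f_\beta(m)\le k\operatorname{vol}_EK(m)$. Therefore
$$\sum_\beta\int\mu_\beta^*f_\beta\,d\gamma\le k\ell V .$$

On the other hand, $K(m+t\bar a_\beta)$ contains a translate of $K(m)$, so $f_\beta(m+t\bar a_\beta)\ge f_\beta(m)$. Hence
$$\int\mu^*_\beta f_\beta\,d\gamma=\int_0^\infty\!\int_{\bar{\mathcal C}+t\bar a_\beta}f_\beta\,d\gamma\,dt\ \ge\ \int_0^\infty \exp(-t)\,V(\delta_\beta)\,dt=V(\delta_\beta).\qquad∎$$

An index set is *dissociated* if it supports no nonzero vector of $L$ with entries in $\{0,\pm1\}$. The next proof uses the counting argument of Eisenbrand and Shmonin [ESh].

**Lemma 3.3.** There is $\rho=O(\ell^4)$, with $\rho\ge\ell$, such that at most $\rho$ elements of any dissociated set $T$ share a block with another element of $T$.

*Proof.* Take a maximal family of $t$ disjoint pairs in $T$, each inside a block. The number to be bounded is at most $3t$. The differences $\delta_1,\dots,\delta_t$ of these pairs have $2^t$ distinct subset sums.

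Let $H$ be the group they generate. Renumber so that $\delta_1,\dots,\delta_r$ is a basis of $H_{\mathbb R}$ of maximal determinant; here $r\le k$. The index of $\langle\delta_1,\dots,\delta_r\rangle$ in $H$ is at most the order of the torsion subgroup of $\Gamma/\langle\delta_1,\dots,\delta_r\rangle$. This is at most $V$ by (V2).

In this basis every $\delta_i$ has coordinates in $[-1,1]$, so the subset sums lie in a box of side $t$. Thus $2^t\le(t+1)^kV$, and $t=O(k\log k)=O(\ell^4)$. ∎

## 4. Gröbner bases and edges of fibers

Write $v\sqsubseteq u$ if $v^+\le u^+$ and $v^-\le u^-$. Call $0\ne u\in L$ *rigid* if

* the only $v\in L$ with $v\sqsubseteq u$ are $0$ and $u$, and
* the supports of $u^+$ and of $u^-$ are each dissociated.

The link between Gröbner bases and edges of fibers is due to Sturmfels and Thomas [ST]. We need only the following.

**Lemma 4.1.** The vector $u$ is rigid in each of these cases:

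(a) $x^{u^+}-x^{u^-}$ belongs to a reduced Gröbner basis of $I_L$;

(b) $u=p-q$, where $p,q$ are consecutive points of a fiber on an edge of its convex hull.

*Proof.* (a) Let $x^{u^+}$ be the leading term. Its proper divisors are standard monomials, as are all divisors of $x^{u^-}$. Distinct standard monomials lie in distinct fibers. Since $|v^+|=|v^-|$ for $v\in L$, both conditions follow.

(b) If $v\in L$ and $v\sqsubseteq u$, then $p-v$ and $q+v$ are fiber points with sum $p+q$. They lie on the edge between $p$ and $q$, so $v\in\{0,u\}$. If $v\in L$ has entries in $\{0,\pm1\}$ and is supported in $\operatorname{supp}u^+$, then $p\pm v$ are fiber points. So $v$ is parallel to $u$, which forces $v=0$ because $u^-\ne0$. The same argument applies to $u^-$. ∎

**Lemma 4.2.** Let $s_1,\dots,s_r\in\Gamma$ span $\Gamma_{\mathbb R}$, and put $Z=Z(s_1,\dots,s_r)$. Suppose $\sum\alpha_is_i=0$ in $\Gamma_{\mathbb R}$, with $\alpha_i\ge0$ and $\sum\alpha_i>Z$. Then there are integers $0\le v_i\le\lceil\alpha_i\rceil$ with $0<\sum v_i\le Z$ and $\sum v_is_i=0$ in $\Gamma$.

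*Proof.* For $\theta\in[0,1)^r$ and $0\le t\le1$, put $v(t)=\lfloor t\alpha+\theta\rfloor$. The mean of $|v(1)|$ over $\theta$ is $\sum\alpha_i$, so we can choose a generic $\theta$ with $|v(1)|\ge Z$. Then $v(t)$ starts at $0$ and increases by one unit vector at a time.

All the elements $\sum v_i(t)s_i$ have images in $\sum\theta_is_i-\sum[0,s_i]$. This generic translate accounts for only $Z$ elements of $\Gamma$. So two of the first $Z+1$ values of $v(t)$ give the same element. Take their difference. ∎

**Theorem 4.3.** There is $\Lambda=O(\ell^{10})$, with $\Lambda\ge1$ and depending only on $\ell$, such that $|u|\le\Lambda V$ for every rigid $u$ in every configuration with $V\le2^\ell$.

Together with Lemma 4.1, this proves Theorem C.

*Proof.* We refine the decomposition into circuits used in [S1, Chapter 4].

*Step 1: write $u$ as a sum of steps.* Call a block $\beta$ *paired* if it contains exactly one index $x$ with $u_x>0$ and exactly one index $y$ with $u_y<0$. In that case put $\delta_\beta=a_x-a_y$ and $m_\beta=\min(u_x,-u_y)$. Put $\delta_\beta=0$ for the other blocks.

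By Lemma 2.2, there are $s_\beta\ge0$ with $\sum s_\beta\le k$ such that
$$|\varphi(\delta_\beta)|\le s_\beta\sum_{\beta'}|\varphi(\delta_{\beta'})|\qquad\text{for every linear form }\varphi. \tag{2}$$
Let $\varepsilon=1/(24\kappa(k+1))$. Call a paired block *light* if $s_\beta\le\varepsilon$. At most $k/\varepsilon$ paired blocks are not light. Partition the light blocks greedily into at most $k/\varepsilon+1$ groups, each with $\sum s_\beta\le2\varepsilon$.

Write
$$u=\sum_{\beta\text{ light}}m_\beta(e_x-e_y)+w .$$
This expresses $u$ as the sum of a multiset of *steps*: $m_\beta$ copies of each $e_x-e_y$, and $|w_i|$ copies of each $\operatorname{sign}(w_i)e_i$. Every nonempty submultiset has a nonzero sum $v\sqsubseteq u$.

*Step 2: decompose into few real relations.* By Lemma 3.3, at most $3\rho+2k/\varepsilon$ elements of $\operatorname{supp}w$ share a block with another. The remaining elements have fewer than $\ell$ independent relations. Consider the vectors
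$$\operatorname{sign}(w_i)\,a_i\quad(i\in\operatorname{supp}w),\qquad d_G=\sum_{\beta\in G}m_\beta\delta_\beta\quad(G\text{ a group}).$$
Their space of relations has dimension at most
$$R=\ell+3\rho+3k/\varepsilon+1=O(\ell^{10}).$$
They satisfy the relation with coefficients $|w_i|$ and $1$. By Carathéodory's theorem, this is a sum of at most $R$ nonnegative relations of minimal support.

Expand each $d_G$. The multiplicity vector of the steps becomes a sum of at most $R$ nonnegative real relations $\alpha$ among the images of the steps.

*Step 3: bound the zonotope of each relation.* We claim that the images of the steps occurring in one $\alpha$ extend to a spanning family with $Z\le2V$. Signs do not affect $Z$.

If no $d_G$ occurs, extend the minimal dependent set to a spanning set of generators with one relation, and apply Lemma 2.1(a).

Otherwise the $a_i$ that occur are independent. Extend them to a basis $\sigma$ consisting of generators. At most $k+1$ of the vectors $d_G\in E$ occur. So the set $U$ of light blocks involved satisfies
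$$\sum_{\beta\in U}s_\beta\le\frac1{12\kappa}.$$
For $I\subset U$ write $\delta_I=(\delta_\beta)_{\beta\in I}$. If $\delta_I$ is independent, apply (V3), (2) and Proposition 3.2 in $\Gamma/\langle\delta_I\rangle$. This gives
$$\sum_{\beta\in U}V(\delta_I,\delta_\beta)\le\frac1{12\kappa}\sum_{\text{all }\beta}V(\delta_I,\delta_\beta)\le\frac{V(\delta_I)}{12}.$$
By induction, $\sum_{I\subset U,\,|I|=m}V(\delta_I)\le V/(12^m\,m!)$.

Sort the bases in the family $(\sigma,\delta_U)$ by their part $\delta_I$. Modulo $\delta_I$, the family $\sigma$ has $|I|$ independent relations. Lemma 2.1(a) and $m^m\le3^mm!$ give
$$Z(\sigma,\delta_U)\le\sum_{I\subset U}(2|I|)^{|I|}V(\delta_I)\le V\sum_{m\ge0}\frac{(2m)^m}{12^m\,m!}\le2V .$$

*Step 4: conclude.* Suppose some $\alpha$ has $|\alpha|>2V$. Lemma 4.2 gives a nonempty submultiset of at most $2V$ steps with sum in $L$. By rigidity this sum is $u$, so $|u|\le4V$. Otherwise there are at most $2VR$ steps in total, and $|u|\le4VR$. ∎

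## 5. Rounding in a fiber

**Proposition 5.1.** Let $j,y,j',y'$ be distinct indices such that $\delta=a_y-a_j$ and $\delta'=a_{y'}-a_{j'}$ are independent. Suppose $V(\delta),V(\delta')\le\nu$, and put $h=\Lambda\nu$.

Let $\mathcal F$ be a fiber, and let $z\in\operatorname{conv}\mathcal F$ satisfy $z_j,z_y,z_{j'},z_{y'}\ge4h$. For every $\omega\in\mathbb R^n$ there is $q\in\mathcal F$ with
$$\omega\cdot q\le\omega\cdot z\qquad\text{and}\qquad q_i\ge z_i-4h\ \text{ for all }i .$$

*Proof.* Let $\mathcal F$ be the fiber over $b$. Let $\pi:\mathbb R^n\to\mathbb R^{n-2}$ replace coordinates $j,y$ by their sum, and coordinates $j',y'$ by their sum. The configuration $\bar\Gamma=\Gamma/\langle\delta,\delta'\rangle$ has $n-2$ generators. By (V2), its volume satisfies $\bar V\le\min(\nu,V)$.

For $t\in\mathbb N^{n-2}$, put
$$\mathcal G_t=\{p\in\mathbb Z^n:Ap=b,\ \pi p\ge t\}.$$
Since $\delta,\delta'$ are independent, $\pi$ is injective on the affine span of $\mathcal G_t$. It maps $\mathcal G_t$ onto a translate of a fiber of $\bar\Gamma$.

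*Step 1: edges are short.* Let $u$ be the difference of consecutive points of $\mathcal G_t$ on an edge of $\operatorname{conv}\mathcal G_t$. Then $\pi u$ is rigid, so $|\pi u|\le\Lambda\bar V\le h$. The vector
$$\tilde u=u-u_y(e_y-e_j)-u_{y'}(e_{y'}-e_{j'})$$
has $|\tilde u|=|\pi u|$ and $A\tilde u\equiv-u_y\delta\pmod{\delta'}$. Also $2A\tilde u/|\tilde u|\in P-P$. By (V2) in $\Gamma/\langle\delta'\rangle$,
$$\frac{2|u_y|}{|\pi u|}\,\bar V\le V(\delta')\le\nu .$$
Thus $|u_y|\le h/2$, and likewise $|u_{y'}|\le h/2$. The entries of $\pi u$ sum to zero, so each has absolute value at most $h/2$. Hence $\|u\|_\infty\le h$.

*Step 2: impose lower bounds.* We claim $z\in\operatorname{conv}\mathcal G_t$ for $t_i=\max(0,\lceil(\pi z)_i-h\rceil)$.

We have $z\in\operatorname{conv}\mathcal G_0$, and we raise the coordinates of $t$ one at a time. To raise $t_i$, slice the current polytope by the hyperplane $(\pi p)_i=(\pi z)_i$. Each vertex of the slice is a vertex of the polytope or lies on an edge. By Step 1, it is a convex combination of points $p$ of the current set with $(\pi p)_i\ge(\pi z)_i-h$. So the same holds for $z$.

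*Step 3: round.* Let $Q=\operatorname{conv}\mathcal G_t$ for this $t$. Choose a vertex $z'$ of $Q\cap\{p_y=z_y,\ p_{y'}=z_{y'}\}$ that minimizes $\omega$. It lies in a face $\Phi$ of $Q$ of dimension $r\le2$.

Choose $r$ independent edge vectors $u^i$ of $\Phi$ as in Step 1, with signs such that $\omega\cdot u^i\le0$. The set $z'+\sum[0,u^i]$ contains a point that differs from a vertex of $\Phi$ by an integer combination of the $u^i$. If that point lies in $\Phi$, it belongs to $\mathcal G_t$ and we stop. Otherwise, move from $z'$ towards it until a smaller face is reached, and repeat there.

We end at $q\in\mathcal G_t$ with $\omega\cdot q\le\omega\cdot z$ and $\|q-z'\|_\infty\le2h+h$. Thus $q_y,q_{y'}$ are within $3h$ of $z_y,z_{y'}$. Together with $\pi q\ge t$, this gives $q_i\ge z_i-4h$ for all $i$. The four special coordinates of $q$ are nonnegative by hypothesis, and the others because $\pi q\ge0$. So $q\in\mathcal F$. ∎

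## 6. Proof of Theorem B

Now $\Gamma=\mathbb Z^{d+1}$, the $a_i$ are distinct, and $\ell=\lceil\log_2V\rceil+1$. By upper semicontinuity of Betti numbers, it suffices to treat a monomial initial ideal $J$.

Choose a weight vector $\omega$ with $\operatorname{in}_\omega I_A=J$ [S1, Proposition 1.11]. Let $\mathcal U\subset L$ correspond to the reduced Gröbner basis, oriented so that $\omega\cdot u>0$. Every $u\in\mathcal U$ is rigid, so $|u|\le\Lambda V$. For $p\in\mathbb N^n$,
$$x^p\in J\iff u\le p\text{ for some }u\in\mathcal U\iff u\le p\text{ for some }u\in L\text{ with }\omega\cdot u>0. \tag{3}$$

### Active pairs

For $B\subset\operatorname{supp}p$, call $(p,B)$ *active* if the simplicial complex
$$K(p,B)=\{F\subset B:x^{p-e_F}\in J\}$$
has nonzero reduced homology over $\Bbbk$. The ideal $J$ has a nonzero Betti number in multidegree $p$ exactly when $(p,\operatorname{supp}p)$ is active [MS, Theorem 1.34]. An active pair has three properties.

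* **(A1)** $x^p\in J$. If $B\ne\emptyset$, then $x^{p-e_B}\notin J$.
* **(A2)** For each $j\in B$ there is $F\subset B\setminus\{j\}$ with $x^{p-e_F}\in J$ and $x^{p-e_F-e_j}\notin J$. Hence some $u\in\mathcal U$ has $u\le p-e_F$ and $u_j=p_j$.
* **(A3)** For each $B'\subset B$ there is an active pair $(p',B')$ with $p'\le p$ and $p'=p$ on $B'$.

The first two hold because the complex is neither void nor a cone. For (A3), remove one index $j$ at a time. The deletion $K(p,B\setminus j)$ and the link $K(p-e_j,B\setminus j)$ cannot both be acyclic.

Fix $p$ with $(p,\operatorname{supp}p)$ active. We must show $|p|=O(\ell^{18}V)$. By (A2), each $p_j\le\Lambda V$.

### Small coordinates

For a block $\beta$, put
$$\nu_\beta=\max_{x,y\in\beta}V(a_y-a_x),\qquad\lambda_\beta=\max_{u\in\mathcal U}|u(\beta)| .$$
Proposition 3.2 and Lemma 2.2 give
$$\sum\nu_\beta\le\kappa V,\qquad\sum\lambda_\beta\le\ell\Lambda V. \tag{4}$$

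A block with at least two elements has $\nu_\beta\ge1$. A singleton block inside $\operatorname{supp}p$ has $\lambda_\beta\ge1$, by (A2). Moreover, $n$ exceeds the number of blocks by at most $c+k<V+k$. Hence
$$n_0:=|\operatorname{supp}p|=O(\ell^{11}V),\qquad\log(2n_0)=O(\ell).$$

By (A1), $T=\{j:p_j\ge2\}$ is the support of a standard monomial, so it is dissociated. Let $C_0\ge48$ be a large absolute constant. Call $j\in T$ *large* if it is the only element of $T$ in its block $\beta$ and
$$p_j>C_0\rho\Lambda\,\nu_\beta+4\lambda_\beta .$$
By Lemma 3.3 and (4), the coordinates that are not large contribute at most
$$n_0+\rho\Lambda V+C_0\rho\Lambda\kappa V+4\ell\Lambda V=O(\ell^{18}V)$$
to $|p|$.

### Large coordinates

For a power of two $N\le\Lambda V$, let $B_N$ be the set of large $j$ with $N\le p_j<2N$. There are $O(\ell)$ such $N$. It remains to prove
$$|B_N|\le6\Lambda V/N. \tag{5}$$

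**Claim.** Let $(p',B)$ be active, with $B\subset B_N$, $p'=p$ on $B$, and $|B|>4\Lambda V/N$. Then there is a nonempty $B_0\subset B$ such that
$$\sum_{i\in B_0}u_i\ge\frac N2|B_0|\qquad\text{for every }u\in\mathcal U\text{ with }u\le p'. \tag{6}$$

The claim implies (5), as follows. By (A3), start with an active pair on $B_N$. Repeatedly apply the claim and remove $B_0$ using (A3), until at most $4\Lambda V/N$ indices remain. By (A1), some $u\in\mathcal U$ lies below the final exponent vector. The exponent vectors only decrease, so this $u$ satisfies (6) for every removed set. These sets are disjoint and $|u|\le\Lambda V$. So at most $2\Lambda V/N$ indices were removed.

*Proof of the claim.* Put
$$\nu=\frac{2N}{C_0\rho\Lambda},\qquad h=\Lambda\nu\le\frac{N}{24\rho}.$$
For $j\in B$, take $F_j$ and $u^j$ from (A2) for the pair $(p',B)$. The block $\beta$ of $j$ has $\nu_\beta\le\nu$ and $\lambda_\beta\le N/2$.

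Since $u^j_j\ge N$, the negative entries of $u^j$ in $\beta$ sum to at most $-N/2$. There are at most $\rho$ of them by Lemma 3.3. Hence some $y_j\in\beta$ has
$$u^j_{y_j}\le-\frac N{2\rho}. \tag{7}$$
Put $\delta_j=a_{y_j}-a_j\ne0$. Then $1\le V(\delta_j)\le\nu\le h$. Different elements of $B$ lie in different blocks, so all the indices $j$ and $y_j$ are distinct.

*Step 1: the $\delta_j$ are not all parallel.* Suppose $\delta_j=m_j\delta$ with $\delta$ primitive. By (V3), $|m_j|\le V(\delta_j)\le\nu$. After changing the sign of $\delta$ if necessary, the set $B'=\{j\in B:m_j>0\}$ has more than $2\Lambda V/N$ elements.

Choose $j\in B'$ maximizing $(\omega_{y_j}-\omega_j)/m_j$. Since $|u^j|\le\Lambda V$, some $i\in B'$ has $u^j_i\le N/2$; in particular $i\neq j$. The vector
$$u'=u^j-m_i(e_j-e_{y_j})+m_j(e_i-e_{y_i})$$
lies in $L$. By the choice of $j$, we have $\omega\cdot u'\ge\omega\cdot u^j>0$.

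Coordinate $j$ has decreased. Only coordinates $y_j$ and $i$ have increased, and $u'_{y_j}\le0$ by (7), while $u'_i\le N/2+\nu\le N-1$. Therefore $u'\le p'-e_{F_j}-e_j$. By (3), this contradicts the choice of $F_j$.

*Step 2: apply rounding.* Choose $j,j'\in B$ with $\delta_j,\delta_{j'}$ independent. Let $\mathcal U'=\{u\in\mathcal U:u\le p'\}$. Suppose some $u\in\operatorname{conv}\mathcal U'$ satisfies $p_i-u_i\ge15h$ for all $i\in B$. The point
$$z=p'-\tfrac13(u+u^j+u^{j'})$$
lies in the convex hull of the fiber containing $p'$, and $\omega\cdot z<\omega\cdot p'$. It has $z_i\ge5h$ on $B$. By (7), it also has $z_{y_j},z_{y_{j'}}\ge N/(6\rho)\ge4h$.

Proposition 5.1 gives a point $q$ of this fiber with $\omega\cdot q<\omega\cdot p'$ and $q_i\ge1$ on $B$. Then $p'-q\le p'-e_B$. So $x^{p'-e_B}\in J$ by (3), contradicting (A1). Thus no such $u$ exists.

*Step 3: dualize.* By Step 2 and the minimax theorem, there is a probability vector $\eta$ on $B$ with
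$$\sum_{i\in B}\eta_i(p_i-u_i)<15h\qquad\text{for all }u\in\mathcal U' .$$
All terms are nonnegative.

The indices with $\eta_i<1/(2n_0)$ carry weight at most $1/2$. The others fall into $O(\ell)$ dyadic classes according to the size of $\eta_i$. Let $B_0$ be the heaviest class. Then $\eta_i\ge1/(O(\ell)|B_0|)$ on $B_0$, so
$$\sum_{i\in B_0}(p_i-u_i)\le O(\ell h)\,|B_0|\qquad(u\in\mathcal U').$$
Since $\ell h\le2N/C_0$, the right side is at most $N|B_0|/2$ when $C_0$ is large. As $p_i\ge N$ on $B_0$, (6) follows. This proves the claim and Theorem B. ∎

## 7. Proof of Theorem A

If $V\le4g$, Theorem A follows from Theorem B. The next two results handle the remaining case.

A *Lawrence prism* is a polytope equivalent to the convex hull of the segments $\{e_\beta\}\times[0,k_\beta]\subset\mathbb R^d\times\mathbb R$, for $\beta=1,\dots,d$ and $k_\beta\in\mathbb N$. Its normalized volume is $\sum k_\beta$.

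**Lemma 7.1.** If $V>4g$, then $P$ is a Lawrence prism.

*Proof.* Let $\sum h_it^i$ be the $h^*$-polynomial of $P$. Its coefficients are nonnegative and sum to $V$, with $h_0=1$ and $h_1\ge c$.

The Ehrhart ring of $P$ over $\mathbb C$ is normal, Cohen–Macaulay, and finite over its subring generated in degree one. By Bertini's theorem, its quotient by $d-1$ general linear forms is the section ring of a line bundle $M$ of degree $V$ on a smooth connected curve. This quotient has Hilbert series $\sum h_it^i/(1-t)^2$. Hence
$$h^0(M)=h_1+2,\qquad h^1(M)=\sum_{i\ge3}(i-2)h_i .$$
If $h^1(M)>0$, Clifford's theorem gives $V\ge2h_1+2\ge2c+2$, that is, $V\le2g-4$. So $h_i=0$ for $i\ge3$.

Treutlein [T] proved that a lattice polytope whose $h^*$-polynomial has degree two satisfies $V\le4h_2+5$. Since $h_2\le V-1-c=g-2$, we get $h_2=0$.

By Batyrev and Nill [BN], a lattice polytope whose $h^*$-polynomial has degree at most one is a Lawrence prism or an iterated pyramid over twice the unit triangle. The latter has $V=4$ and is excluded. ∎

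**Proposition 7.2.** If $P$ is a Lawrence prism, then $\operatorname{reg}I_A=O(g\log g)$.

We use a classical pigeonhole fact; compare [DGS].

> **(P)** Any $r$ positive integers that are at most $s$, and any $s$ positive integers that are at most $r$, have equal nonempty subsums.

To see this, assume by symmetry that the total of the first list is at most that of the second. Subtract each of its $r+1$ partial sums from the least partial sum of the second list that is at least as large. The differences lie in $\{0,\dots,r-1\}$, so two of them agree.

*Proof of Proposition 7.2.* The points of $A$ lie in $d$ rows and include the endpoints of each row. Exactly $V+d-n=g-2$ lattice points of $P$ are missing from $A$. Call the distance between consecutive points of $A$ in a row a *gap*. Every gap is less than $g$, and
$$\sum(\text{gap}-1)=g-2. \tag{8}$$

Number the points row by row, upwards within each row. Let $J$ be the initial ideal for the reverse lexicographic order with $x_1<\dots<x_n$. It suffices to bound $\operatorname{reg}S/J$.

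View a monomial as a collection of tokens on the points. A *move* sends tokens to points in their own rows, with total height change zero. The results of all moves form the fiber. A move is *good* if it has a *leader*: a token that moves down and whose starting index is least among the moving tokens.

A monomial lies in $J$ exactly when it has a good move. A good move increases the exponent at the first index that changes, so it gives a smaller monomial. Conversely, given a smaller monomial in the fiber, cancel common factors and match the remaining tokens of each row in increasing order. The first remaining token moves down.

**Step 1: minimal good moves use at most $15g$ tokens.** Here *minimal* means that shortening paths yields no other good move with the same leader.

For each moving token, let $R$ be the set of amounts by which its path can be shortened while still ending in $A$. For the leader we require that it still moves, and we discard its set if $R=\{0\}$. Each $R$ contains $0$ and misses at most $g-2$ integers of $[0,\max R]$. Call its least positive element its *last step*; this is less than $g$.

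Let $X$ be the sum of the sets $R$ for upward tokens, and $Y$ the sum for downward tokens. Minimality gives $X\cap Y=\{0\}$, and we have $|\max X-\max Y|<g$. These properties are symmetric in $X$ and $Y$. So it suffices to show that $Y$ has at most $7g$ summands.

Suppose it has $r>7g$. Let $s$ be the $g$-th smallest last step among them. Then:

* $X$ has fewer than $s$ summands, by (P).
* Each summand of $X$ has maximum less than $gs$, because $Y$ contains $g$ distinct positive integers that are at most $gs$.
* At most one summand of $X$ has maximum at least $4g$. The sum of two such sets would contain every integer of $[2g,4g]$, and $Y$ meets this interval.

Thus $\max X\le5gs$. But $\max Y\ge(r-g)s>6gs$, a contradiction.

**Step 2: a recursion.** For a monomial $m\notin J$ in $x_j,\dots,x_n$, put
$$J(m,j)=(J:m)\cap\Bbbk[x_1,\dots,x_j].$$
Let $r(m,j)$ be the regularity of the quotient of $\Bbbk[x_1,\dots,x_j]$ by this ideal, with $r(m,0)=0$.

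If $x_j\in J(m,j)$, or if $x_j$ divides no minimal generator of $J(m,j)$, then $r(m,j)=r(m,j-1)$. Otherwise call $(m,j)$ *branching*. In that case the exact sequence for multiplication by $x_j$ gives
$$r(m,j)\le\max\{r(mx_j,j)+1,\ r(m,j-1)\}.$$
So $\operatorname{reg}S/J$ is at most the greatest length of a sequence $j_1\ge j_2\ge\cdots$ for which every $(x_{j_1}\cdots x_{j_{t-1}},j_t)$ is branching. Fix such a sequence, and call each maximal run of equal indices a *visit*.

**Step 3: the length of a visit.** Let $H^\uparrow(m)$ be the least $H$ such that at least $16g$ tokens of $m$ have a gap of size at most $H$ directly above them. If there is no such $H$, put $H^\uparrow(m)=16g$. Define $H^\downarrow(m)$ in the same way.

Consider a visit to $j$ that starts at $m$. Put $f^\uparrow=H^\uparrow(m)-1$ if there is a gap above $a_j$, and $f^\uparrow=0$ otherwise. Define $f^\downarrow$ similarly. We show that the visit has length at most $f=f^\uparrow+f^\downarrow$.

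Let $w$ be a minimal generator of $J(m,j)$ divisible by $x_j$. Every good move of $mw$ moves all tokens of $w$, so its leader starts at an index at most $j$. Call the tokens of $w$ at $j$, other than the leader, *marked*. Choose a good move and leader minimizing first the total path length of the marked tokens, and then the total path length of all tokens. By Step 1, at most $15g$ tokens move.

Suppose that $H=H^\uparrow(m)$ marked tokens move up. Then $H\ne16g$, so $m$ has at least $g$ unmoved tokens with upper gap at most $H$. Apply (P) to these $g$ gaps and the last steps of the $H$ marked tokens. We can then retract some marked tokens by one step, and compensate by moving some tokens of $m$ up one step. The move stays good, since the new tokens start at indices at least $j$. This contradicts the choice of move.

The same argument applies downwards, so there are at most $f$ marked tokens. The leader can be a token of $w$ at $j$ only if $w$ is a power of $x_j$. Thus the exponent of $x_j$ in $w$ is at most $f$, or at most $f+1$ if $w$ is a power of $x_j$. It follows that the visit cannot continue beyond $mx_j^f$.

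**Step 4: counting.** Each visit has length at most $32g$. Along the sequence, $H^\uparrow$ and $H^\downarrow$ do not increase. So the visits fall into $O(\log g)$ consecutive phases, in each of which the starting values satisfy
$$2^a\le H^\uparrow<2^{a+1},\qquad2^b\le H^\downarrow<2^{b+1}$$
for fixed $a$ and $b$.

At the start of the last visit of a phase, fewer than $32g$ tokens have upper gap less than $2^a$ or lower gap less than $2^b$. So the visits to such points in this phase have total length at most $64g$.

For any other visited point that has an upper gap,
$$f^\uparrow\le2(2^a-1)\le2(\text{upper gap}-1),$$
and likewise for $f^\downarrow$. By (8), these visits have total length at most $4g$.

Each phase therefore has length at most $68g$, and $\operatorname{reg}S/J=O(g\log g)$. This proves Proposition 7.2 and Theorem A. ∎
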